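\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{On the reflection principle at nonminimal points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\C^N$ be a holomorphically nondegenerate real-analytic
hypersurface. Let $f$ be holomorphic on one side of $M$, smooth up to
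$M$, and send $M$ into a real-analytic hypersurface $M'\subset\C^N$. We
prove that $f$ either sends the whole side into $M'$ or extends
holomorphically across $M$. Nothing is assumed about the type of $M$,
the geometry of $M'$, or the Taylor series of $f$. This extends the
general reflection principle of Baouendi and Rothschild from $\C^2$ to
all dimensions. In higher codimension, we prove the corresponding
theorem for minimal targets and show that it can fail for nonminimal
ones.

The main step is to show that the Jacobian of $f$ cannot vanish to
infinite order. For this we compare two singular Pfaffian systems on
$M$, one satisfied by the infinitesimal automorphisms and the other by
the reciprocal of the normal derivative of $f$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $M'$ be real-analytic hypersurfaces in $\C^N$, and let
$\Omega$ be one of the two sides of $M$ in a small ball about a point
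$p\in M$. Consider a holomorphic mapping $f\colon\Omega\to\C^N$ which
is smooth (meaning $C^\infty$) up to $M$ and sends $M$ into $M'$. When
$N=1$, the Schwarz reflection principle continues $f$ across $M$. We
study the problem of determining the hypersurfaces for which the same
holds when $N\geq2$. We refer to \cite{BER} for the basic notions of CR
geometry.

The first results, for strictly pseudoconvex hypersurfaces, are due to
Pinchuk and Lewy. They were extended to essentially finite
hypersurfaces, under nonvanishing conditions on the Taylor series of
$f$, in \cite{BJT}, \cite{BR1}, \cite{DF}. In $\C^2$, the problem was
solved by Baouendi and Rothschild \cite{BR2}: if $M$ is not Levi flat,
then $f$ extends unless $f(\Omega)\subset M'$.

In higher dimensions, the natural hypothesis is that $M$ be
\emph{holomorphically nondegenerate}, i.e.\ that no nonzero germ of a
holomorphic vector field $\sum\xi_j(Z)\,\partial/\partial Z_j$ be
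tangent to $M$. Baouendi, Huang and Rothschild \cite{BHR} showed that
this condition is necessary unless all CR functions extend. They also
showed that it is sufficient when $M$ and $M'$ are algebraic and the
Jacobian determinant $\Jac f$ is not identically zero. For
real-analytic hypersurfaces, Merker \cite{Mer} proved sufficiency when
$f|_M$ is a diffeomorphism and $M$ is \emph{minimal}, i.e.\ contains no
complex hypersurface. At nonminimal points, Meylan \cite{Mey} and
Huang, Merker and Meylan \cite{HMM} obtained extension under finiteness
conditions on both the hypersurfaces and the mapping. Our first result
settles the problem at every point.

\begin{Thm}\label{main1}
Let $M,M'\subset\C^N$ be real-analytic hypersurfaces, with $M$
holomorphically nondegenerate, and let $\Omega$ be a side of $M$ at
$p\in M$. Let $f\colon\Omega\to\C^N$ be holomorphic and smooth up to
$M$, with $f(M)\subset M'$. Then either $f(\Omega)\subset M'$ near $p$,
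or $f$ extends holomorphically to a neighborhood of $p$.
\end{Thm}

In particular, $f$ extends if $\Jac f\not\equiv0$, or if $M'$ contains
no complex curve. The theorem also gives unique continuation: if
$f-f(p)$ vanishes to infinite order at $p$, then $f(\Omega)\subset M'$.
The following simple examples show that the hypotheses are needed.

\begin{Ex}
Suppose that $M$ contains $\{w=0\}$, is tangent at $0$ to
$\{\im w=0\}$, and admits a nonzero tangent holomorphic vector field
$\xi$. Put $h=\exp(-(-iw)^{-1/2})$. On the upper side of $M$, the
mapping $Z\mapsto\exp(h(Z)\xi)(Z)$ is holomorphic and smooth up to $M$,
and it preserves $M$ (cf.\ \cite{BHR}). It has the Taylor series of the
identity at $0$, so it does not extend. Thus, at a nonminimal point,
holomorphic nondegeneracy is equivalent to the validity of
Theorem~\ref{main1}.
\end{Ex}

\begin{Ex}
The mapping $(z,w)\mapsto(zw^{k+1/2},w)$ is holomorphic on one side of
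$\im w=|z|^4|w|^{4k+2}$ and of class $C^k$ up to this hypersurface,
which it sends into $\im w=|z|^4$. It does not extend near $0$.
\end{Ex}

The main case of Theorem \ref{main1} follows from a result in arbitrary
codimension. Let $M=\{\rho=0\}$, $\rho=(\rho_1,\dots,\rho_d)$, be a
generic submanifold. A \emph{wedge} with edge $M$ at $p$ is a set
$\{Z\in U\colon\rho(Z,\bar Z)\in\Gamma\}$, where $U$ is a small
neighborhood of $p$ and $\Gamma\subset\R^d$ is an open convex cone. A
real-analytic generic submanifold is \emph{minimal} at a point if the
CR vector fields, their conjugates and all their commutators span the
complexified tangent space there.

\begin{Thm}\label{main2}
Let $M,M'\subset\C^N$ be real-analytic generic submanifolds of the same
dimension, with $M$ holomorphically nondegenerate. Let $f$ be a
$\C^N$-valued holomorphic mapping in a wedge with edge $M$ at $p$,
smooth up to the edge, with $f(M)\subset M'$. Assume that
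\begin{enumerate}
\item[(i)] $\Jac f\not\equiv0$;
\item[(ii)] $M'$ is minimal at $f(p)$.
\end{enumerate}
Then $f$ extends holomorphically to a neighborhood of $p$.
\end{Thm}

The source need not be minimal at $p$. In contrast with the
hypersurface case, condition (ii) cannot be omitted, even for algebraic
manifolds.

\begin{Ex}
In $\C^3$, let $M=\{|z_1|^2+|z_2|^2=1,\ \im t=0\}$, $p=(0,1,0)$, and
$M'=\{\im w=|z|^2,\ \im t=0\}$. Both manifolds are holomorphically
nondegenerate. Put
\[
e(t)=\prod_{j\geq1}\frac{t}{t+i4^{-j}},\qquad
B(t)=\prod_{j\geq1}\frac{t-i4^{-j}}{t+i4^{-j}}.
\]
For $-\pi/4<\arg t<5\pi/4$, the function $B$ is bounded and
$e=O(|t|^k)$ for all $k$. For real $t\neq0$ we have $|B|=1$ and
$e^2=B|e|^2$. Let $g$ be holomorphic for $\im t>0$ and smooth up to
$\R$, with $\im g=|e|^2$ on $\R$ near $0$. Then
\[
f(z_1,z_2,t)=\Big(\frac{ez_2}{1+Bz_1},\
g-\frac{2ie^2z_1}{1+Bz_1},\ t\Big)
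\]
is holomorphic for $|z_1|<1/2$, $\im t>0$, and smooth up to $\im t=0$.
For real $t$, the imaginary part of its second component is
$|e|^2(1-|z_1|^2)/|1+Bz_1|^2$, so $f(M)\subset M'$. The Jacobian
$2ie^3/(1+Bz_1)^3$ vanishes to infinite order at $p$ but not
identically. Hence $f$ does not extend.
\end{Ex}

We mention two related results. In $\C^2$, Ebenfelt and Huang \cite{EH}
treated mappings that are only continuous up to $M$. Without one-sided
extension, even smooth CR diffeomorphisms between holomorphically
nondegenerate hypersurfaces can fail to be analytic \cite{KL}.

The proof of Theorem \ref{main2} runs as follows. If $\Jac f$ vanishes
to finite order, we reflect along arcs through $p$. To exclude infinite
order, we prolong two linear systems on $M$ to Pfaffian systems with
singularities, and restrict these to an arc. The first system describes
the infinitesimal automorphisms of $M$. Minimality of $M'$ forces its
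monodromy to be trivial, and it follows that its solutions involve no
fractional powers. The second system is satisfied by the reciprocal of
the normal derivative of $f$, and infinite order vanishing forces it to
have a solution whose exponential part does involve fractional powers.
We show that these two facts are incompatible. Prolongation to a
complete system is used in CR geometry in \cite{Han}; singular Pfaffian
systems at nonminimal points, and their restriction to transversal
curves, are due to Ebenfelt \cite{E}. Irregular singularities and
monodromy were used for nonminimal hypersurfaces in \cite{KS},
\cite{KL}.

\section{The Jacobian at the edge}\label{setup}

In this section and the next, $M$, $M'$ and $f$ are as in Theorem
\ref{main2}, but (ii) is assumed only where stated. We take $p=f(p)=0$
and coordinates $Z=(z,w)\in\C^n\times\C^d$ in which
\[
\rho=\im w-\phi(z,\bar z,\re w),\qquad \phi(0)=0,\quad d\phi(0)=0,
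\]
and $(0,\dots,0,1)\in\Gamma$. We denote the wedge by $\cW$. On $M$ we
use the coordinates $x=(\re z,\im z,\re w)=(x',s)\in\R^m$, where
$m=2n+d$ and $s=\re w_d$. Complex values of $x$ parametrize the
complexification $\cM=\{(Z,\zeta)\colon\rho(Z,\zeta)=0\}$, which is
also a graph $w=Q(z,\zeta)$. Put $\cO=\C\{x\}$, and let $K$ be its
field of fractions.

The vector fields $L_j=\partial_{z_j}+Q_{z_j}\cdot\partial_w$ commute,
and so do their conjugates $\bar L_j$. A meromorphic germ on $\cM$ is
annihilated by all $\bar L_j$ exactly when it is a function of $Z$
alone. A point of $M$ is \emph{finitely nondegenerate} if the rows of
the $d\times N$ matrices $\bar L^\alpha\rho_Z$ span $\C^N$ there. By
\cite[Chapter XI]{BER}, holomorphic nondegeneracy is equivalent to
finite nondegeneracy outside a proper analytic subset. It is also
equivalent to the condition that the derivatives $Q_{z^\beta}(z,\zeta)$
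together have generic rank $N$ in $\zeta$.

Objects attached to $M'$ carry a prime, and we split $f=(F,G)$
according to $Z'=(z',w')$. Since $\rho'(f,\bar f)$ vanishes on $M$,
there is a smooth \emph{real} $d\times d$ matrix $a$ with
\begin{equation}\label{normal}
\rho'_{Z'}(f,\bar f)\,f_Z=a\,\rho_Z\quad\text{on }M.
\end{equation}
The function $\kappa=\det\rho'_{w'}(f,\bar f)$ is smooth and
nonvanishing near $0$. A hat denotes the Taylor series at $0$, and a
function is \emph{flat} if this series is zero. Our main technical
result is the following.

\begin{Thm}\label{tech}
If $M'$ is minimal at $0$, then $\Jac f$ is not flat.
\end{Thm}

\section{Preliminaries}

By an \emph{arc} we mean a curve $\gamma(t)=(c(t),t)$ in the
coordinates $x$, where $c$ is a real polynomial mapping with $c(0)=0$
and $c'(0)$ small. For small complex $t$, write
$\gamma(t)=(Z(t),\zeta(t))\in\cM$. Then $Z(t)\in\cW$ if $\im t>0$, and
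$\overline{\zeta(t)}\in\cW$ if $\im t<0$.

Let $\cA$ be the ring of germs at $0$ of functions that are holomorphic
in an upper half-disc and smooth up to the real axis. The restrictions
of $f$ and its derivatives to an arc lie in $\cA$. We use the following
standard facts.
\begin{itemize}
\item If $0\neq g\in\cA$, then $\log|g|$ is integrable on the real
axis near $0$.
\item If $g_1,g_2\in\cA$, $g_2$ is not flat, and $g_1/g_2$ is bounded
on the real axis, then $g_1/g_2\in\cA$.
\item A nonzero function that is holomorphic in $\cW$ and smooth up to
$M$ cannot vanish on an open subset of $M$.
\end{itemize}

\begin{Lem}\label{basic}
Put $T=\det(L_jF_k)$.
\begin{enumerate}
\item[(a)] On $M$ we have $\kappa\Jac f=T\det a\,\det\rho_w$.
\item[(b)] At a finitely nondegenerate point where $\det a\neq0$, we
have $\Jac f\neq0$, and the image point is finitely nondegenerate. In
particular, $M'$ is holomorphically nondegenerate near $0$.
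\item[(c)] If $\Jac f$ is flat, then so is $\det a$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (a), replace the last $d$ rows of $f_Z$ by the two sides of
\eqref{normal} and take determinants. For (b), apply $\bar L^\alpha$ to
\eqref{normal}. Since $a$ is invertible, the rows of the matrices
$(\bar L^\alpha\rho'_{Z'}(f,\bar f))f_Z$ span $\C^N$. This gives both
assertions at the point, and such points are dense by (a). For (c),
choose $0\neq v\in\C[[Z]]^N$ with $\hat f_Zv=0$. If $\det\hat a\neq0$,
then $\rho_Zv=0$ formally on $M$. Applying all $\bar L^\alpha$ gives
$v=0$, a contradiction.
\end{proof}

The next proof combines the usual reflection identities (\cite{BJT},
\cite{BR1}) with the substitution used in Tougeron's implicit function
theorem.

\begin{Pro}\label{nonflat}
If $\Jac f$ is not flat, then $f$ extends holomorphically near $0$.
\end{Pro}

\begin{proof}
Applying the $L_j$ repeatedly to $G=Q'(F,\bar f)$ and using Cramer's
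rule, we find that
\begin{equation}\label{refl}
T^{2|\beta|}\,Q'_{z'^\beta}(F,\bar f)
\quad\text{is a polynomial in the }L^\alpha f.
\end{equation}
By Lemma \ref{basic}(b), we can choose $N$ components
$\Psi(z',\zeta')$ of the $Q'_{z'^\beta}$ with
$\det\Psi_{\zeta'}\not\equiv0$. By Lemma \ref{basic}(a), $T$ is not
flat. The formal mapping $\cM\to\cM'$ induced by $f$ has Jacobian
$T\,\overline{\Jac f}$ in the coordinates $(z,\zeta)$, $(z',\zeta')$,
so composition with it is injective on power series. Hence
$\det\Psi_{\zeta'}(F,\bar f)$ is not flat. For $v$ in a suitable open
ball, neither this function nor $T$ is flat along the arc
$\gamma(t)=(vt,t)$.

Restrict all functions to such an arc and put $y=\bar f$. By
\eqref{refl}, $u=\Psi(F,y)$ has components in $\cA$. Let $k$ be the
order of $\det\Psi_{\zeta'}(F,y)$, let $y_0$ be the Taylor polynomial
of $y$ of degree $2k+2$, and write $y=y_0+t^{k+1}y_1$. Then $y_1(0)=0$.
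The matrix $J=\Psi_{\zeta'}(F,y_0)$ has entries in $\cA$ and
determinant of order $k$. Taylor's formula gives
\[
g+y_1+t^{k+1}J^{-1}\Phi(t,F,y_1)=0,\qquad
g=t^{-k-1}J^{-1}\big(\Psi(F,y_0)-u\big),
\]
where $\Phi$ is holomorphic and $O(|y_1|^2)$. The matrix
$t^{k+1}J^{-1}$ has entries in $\cA$. The equation shows that $g\to0$
on the real axis, so $g$ has entries in $\cA$ as well. By the implicit
function theorem, $y_1$ is a holomorphic function of
$(t,F,g,t^{k+1}J^{-1})$. Thus both $f\circ\gamma$ and its conjugate
have components in $\cA$, and $f\circ\gamma$ is analytic at $0$.

Let $f_j(x)$ be the homogeneous terms of the Taylor series of $f|_M$.
We have shown that $\sup_j|f_j(v,1)|^{1/j}<\infty$ for all $v$ in a
ball. By Baire's theorem the bound is uniform on a smaller ball.
Chebyshev's inequality for polynomials then gives
$|f_j(x)|\leq C^j|x|^j$ for complex $x$. So $\hat f$ converges to a
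holomorphic mapping $f_0$. For $v$ in the ball, $f$ and $f_0$ agree
near $0$ on the corresponding arc, and hence on a half-disc of fixed
radius. They therefore agree on an open subset of $M$, and so in $\cW$
near $0$.
\end{proof}

We next introduce two linear systems. Let $\Theta$ be a matrix over
$\cO$ whose columns are linearly independent over the meromorphic
functions of $Z$. By the Wronskian criterion, this means that the
matrices $\bar L^\alpha\Theta$, stacked together, have full column
rank. Hence there is a matrix $S$ of polynomials in the $\bar L_j$,
with coefficients in $K$, such that $S(\Theta\xi)=\xi$ whenever all
$\bar L_j\xi$ vanish. Let $P$ be the system
\[
h-\Theta Sh=0,\qquad \bar L_jSh=0\quad(1\leq j\leq n).
\]
Off the poles of $S$, the equation $Ph=0$ says exactly that
$h=\Theta\xi$ with $\xi$ annihilated by the $\bar L_j$. It has the
differential consequences
\begin{equation}\label{power}
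\bar L_j^{\,l}h=(\bar L_j^{\,l}\Theta)\,Sh.
\end{equation}
We write $P_0,S_0$ in the case $\Theta=\rho_Z$. We write $P_1,S_1$ in
the case $\Theta=\mu$, where the row $\mu$ is a maximal family of
$d\times d$ minors of $\rho_Z$ that is independent over the meromorphic
functions of $Z$.

An \emph{infinitesimal automorphism} is a meromorphic germ
$X=\xi(Z)\cdot\partial_Z+\eta(\zeta)\cdot\partial_\zeta$ tangent to
$\cM$. The formulas $h=\rho_Z\xi$, $\xi=S_0h$, $\eta=-\bar S_0h$
identify these germs with the solutions of
\begin{equation}\label{aut}
P_0h=0,\qquad\bar P_0h=0.
\end{equation}
We call a nonzero meromorphic germ $r$ on $\cM$ \emph{bifractional} if
\begin{equation}\label{bifrac}
r=\frac{\mu\,\xi_2(Z)}{\mu\,\xi_1(Z)}
 =\frac{\bar\mu\,\eta_2(\zeta)}{\bar\mu\,\eta_1(\zeta)}
\end{equation}
for some meromorphic columns $\xi_i,\eta_i$. By \eqref{normal} and the
Cauchy--Binet formula, this notion is invariant under local
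biholomorphisms. The first representation exists exactly when the
entries of $(\mu,r\mu)$ are dependent over the meromorphic functions of
$Z$. Thus $r$ is bifractional if and only if
\begin{equation}\label{wronsk}
\text{all maximal minors of }
\big(\bar L^\alpha(\mu,r\mu)\big)_\alpha\text{ and }
\big(L^\alpha(\bar\mu,r\bar\mu)\big)_\alpha\text{ vanish.}
\end{equation}
After division by a power of $r$, these are polynomial differential
equations over $\cO$ for the form $dr/r$.

Suppose now that $M$ has minimal points arbitrarily close to $0$.
Choose iterated commutators $E_1,\dots,E_m$ of the $L_j,\bar L_j$ such
that, for each $i$, those of length $\leq i$ form a $K$-basis for the
span of all commutators of length $\leq i$. Giving $E_j$ its length as
\emph{weight} defines a filtration of the differential operators. The
following lemma provides the prolongation.

\begin{Lem}\label{prolong}
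For each $l\geq1$ there are $k\geq l$ and $0\neq\Delta\in\cO$ such that
every monomial $E^\alpha$ of weight $i\geq k$ can be written
\[
E^\alpha=\sum_j\big(A_jL_j^l+A_j'\bar L_j^{\,l}\big)+A_0,
\]
where the operators $A_j,A_j'$ $(j\geq1)$ have weight $\leq i-l$, $A_0$
has weight $<i$, and all coefficients lie in $\cO[1/\Delta]$.
\end{Lem}

\begin{proof}
The graded algebra of the operators with coefficients in $K$ is the
enveloping algebra $\mathcal U$ of a nilpotent Lie algebra
$\mathfrak n$ over $K$, generated by the classes of the
$L_j,\bar L_j$. Let $I$ be the left ideal generated by their $l$th
powers. Each generator $Y$ acts locally nilpotently on $\mathcal U/I$,
because $\operatorname{ad}Y$ is locally nilpotent on $\mathcal U$.

If $Y'\in\mathfrak n$ acts locally nilpotently, then so does
$\exp(c\operatorname{ad}Y)Y'$, which acts as $e^{cY}Y'e^{-cY}$. The span
of the elements acting locally nilpotently is therefore stable under
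each $\operatorname{ad}Y$, and so equals $\mathfrak n$. The
Poincar\'e--Birkhoff--Witt theorem, applied to a basis of such
elements, shows that $\mathcal U/I$ is finite dimensional. Since $I$ is
graded, it contains all elements of weight $\geq k$ for some $k$. These
form a finitely generated left ideal, so one denominator $\Delta$
suffices.
\end{proof}

Minimality of the target enters through the following lemma, which is
proved by continuation along Segre chains (cf.\ \cite[Chapter X]{BER}).

\begin{Lem}\label{continue}
If $M'$ is minimal at $0$, there is a connected neighborhood $O$ of $0$
in $\cM'$ with the following property. Every germ, at any point of $O$,
of an infinitesimal automorphism or of a bifractional function extends
to a single-valued meromorphic one on $O$.
\end{Lem}

\begin{proof}
Such a germ continues along any path in a leaf $\{Z'=\text{const}\}$.
Indeed, the expression $\rho'_{Z'}\xi(Z')$, respectively the first
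quotient in \eqref{bifrac}, is meromorphic near the whole leaf, and the
equations \eqref{aut}, respectively \eqref{wronsk}, persist by the
identity theorem. The same holds for the leaves
$\{\zeta'=\text{const}\}$. So germs continue along all chains of
complex flow lines of the $L'_j,\bar L'_j$ in a fixed neighborhood of
$0$.

By minimality and Chow's theorem, the endpoint of a suitable chain
starting at $0$ is a submersive function of the flow times at some
small value $t^0$. Follow this chain by the reverse flows, with times
frozen at $t^0$. We obtain a submersion sending $t^0$ to $0$. A local
section of it gives a chain from $0$ to $y$ depending continuously on
$y$ in a neighborhood $O$ of $0$. Given a germ at $y_0\in O$, continue
it back to $0$ along the chain of $y_0$, and then forward along the
chain of each $y\in O$. This is the required extension.
\end{proof}

Finally, we recall three facts about ordinary differential equations.
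\begin{itemize}
\item (Hukuhara--Turrittin; see \cite{Was}.) A system $V'=A(t)V$ over
$\C((t))$ has a formal fundamental matrix
$\hat H(t^{1/\nu})\,t^Ce^{\mathcal Q}$. Here $\hat H$ is an invertible
matrix of formal Laurent series, $C$ is constant and commutes with
$\mathcal Q$, and $\mathcal Q$ is diagonal. The entries of
$\mathcal Q$, called the \emph{exponents}, are polynomials in
$t^{-1/\nu}$ without constant term. If $A$ converges, every direction
lies in a sector on which a true fundamental matrix has this asymptotic
expansion.
\item (Birkhoff; see \cite{Sib}.) A holomorphic invertible matrix on
$\{|\tau|>R\}$ is a product $HY$, where $H$ is meromorphic at $\infty$
and $Y$ is entire and everywhere invertible.
\item (Ramis--Sibuya \cite{RS}.) Let $\Phi$ be holomorphic near
$(0,0)$. Every formal power series solution without constant term of
$t^ju'=\Phi(t,u)$ is the asymptotic expansion of a true solution on a
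sector about the positive axis.
\end{itemize}

\begin{Lem}\label{ode}
Let $A$ be meromorphic at $0$. Suppose that all solutions of $V'=A(t)V$
are single-valued, and that their entries are quotients of bounded
holomorphic functions in both the upper and the lower half-disc. Then
there is a basis of solutions $e^{\lambda_j/t}V_j(t)$ with
$\lambda_j\in\C$ and $V_j$ meromorphic at $0$.
\end{Lem}

\begin{proof}
Suppose that an exponent has degree $\alpha>1$ in $1/t$. Then some
solution has norm at least $\exp(c|t|^{-\alpha})$ on a sector inside
one of the half-discs. A bounded common denominator $g\not\equiv0$ of
its entries is therefore $O(\exp(-c|t|^{-\alpha}))$ there. A disc of
radius $\epsilon|t|$ about a point $t$ on the bisector has harmonic
measure at least $c'|t|$, as seen from a fixed point of the half-disc.
The two-constants theorem gives $g\equiv0$. Hence all exponents have
degree at most $1$.

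Put $\tau=1/t$ and factor a fundamental matrix as $HY$. The matrices
$Y^{(j)}Y^{-1}$ are entire and meromorphic at $\infty$, so they are
polynomials in $\tau$. Their degrees are bounded independently of $j$.
This is seen by computing them from a formal fundamental matrix of the
system for $Y$, in which $d\mathcal Q/d\tau$ contains no positive power
of $\tau$. They are therefore linearly dependent over $\C$. Thus $Y$
satisfies a scalar equation with constant coefficients, and its entries
are exponential polynomials. Every solution of the original system is
then a sum $\sum e^{\lambda/t}V_\lambda(t)$ with $V_\lambda$
meromorphic, and each summand is again a solution.
\end{proof}

\section{Proof of Theorem \ref{tech}}

Assume that $M'$ is minimal at $0$ and, to reach a contradiction, that
$\Jac f$ is flat. Since $f$ is a local CR diffeomorphism on a dense
subset of $M$, Lemma \ref{prolong} applies to $M$ as well as to $M'$.
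Fix $l$ greater than the orders of $S_0$ and $S_1$, and take $k$ and
$\Delta$ from that lemma. We replace $\Delta$ by a multiple whenever
finitely many further denominators from $\cO$ occur. In particular, we
assume that $M$ is finitely nondegenerate where $\Delta\neq0$.

By \eqref{power}, its conjugate and Lemma \ref{prolong}, the module of
differential operators acting on $h$, modulo the consequences of
\eqref{aut}, is finitely generated over $\cO[1/\Delta]$. After
enlarging $\Delta$, it is free. Choosing a basis, we see that
\eqref{aut} is equivalent, off $\{\Delta=0\}$, to an integrable
Pfaffian system
\begin{equation}\label{pfaff}
\partial_iV=B_iV,\qquad 1\leq i\leq m.
\end{equation}
Here $V$ is a finite (possibly empty) list of derivatives of components
of $h$, and the $B_i$ have entries in $\cO[1/\Delta]$. Every derivative
of $h$, and hence of $X$, is a linear form in $V$ over this ring. Each
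such formula uses only finitely many derivatives of \eqref{aut}.

In the same way, the infinitesimal automorphisms $(\xi',\eta')$ of
$\cM'$ on $O$ form a finite dimensional space. Choose a holomorphic
germ $e(Z')\not\equiv0$ such that all $e\xi'$ and $\bar e\eta'$ are
holomorphic near $0$. We call an arc \emph{good} if none of $\Delta$,
$\Jac f$, $e\circ f$ vanishes identically on it.

The second system concerns the real function $b=1/\det a$. By
\eqref{normal}, $a^{-1}\rho'_{w'}(f,\bar f)$ is the product of $\rho_Z$
with the last $d$ columns of $f_Z^{-1}$, which are CR. The Cauchy--Binet
formula and the reality of $b$ give
\begin{equation}\label{twist}
P_1(\kappa b)=0,\qquad\bar P_1(\bar\kappa b)=0
\end{equation}
wherever $\Delta\det a\neq0$. Let $W$ be the list of all $E^\alpha b$
of weight $<k$. By \eqref{power}, $L_j^lb$ and $\bar L_j^{\,l}b$ are
combinations of derivatives of $b$ of lower weight. Lemma \ref{prolong}
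and induction on the weight now show that
\begin{equation}\label{closed}
\text{every derivative of $b$ is a linear form in $W$ over }
C^\infty(M)[1/\Delta].
\end{equation}

\begin{Pro}\label{mono}
Let $\gamma$ be a good arc. Then $f$ extends biholomorphically near
$\gamma(s)$ for every small real $s\neq0$. Moreover, the restriction of
\eqref{pfaff} to $\gamma$ has a basis of solutions
$e^{\lambda_j/t}V_j(t)$ with $V_j$ meromorphic at $0$.
\end{Pro}

\begin{proof}
By \eqref{closed}, wherever $W\circ\gamma$ is defined it satisfies a
linear differential equation whose coefficients are continuous for all
small $s\neq0$. So $b$ cannot become infinite at such an $s$. Since
$\det a\neq0$ on a dense subset of the arc, it follows that
$\det a\neq0$ at $\gamma(s)$ for all small $s\neq0$. The first
assertion follows from Lemma \ref{basic}(b) and Proposition
\ref{nonflat}, applied at $\gamma(s)$.

Take a solution of the restricted system near a small $s_1>0$. By
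integrability, it comes from an infinitesimal automorphism at
$\gamma(s_1)$. Push this forward by $(f,\bar f)$ and extend the result
to $(\xi',\eta')$ on $O$ by Lemma \ref{continue}. The functions
\[
h^+=\rho_Z\,f_Z^{-1}\,\xi'(f(Z)),\qquad
h^-=-\rho_\zeta\,\bar f_\zeta^{-1}\,\eta'(\bar f(\zeta))
\]
are meromorphic on $\cM$ near the points $\gamma(t)$, $t\neq0$, with
$\im t\geq0$ and $\im t\leq0$ respectively. They agree near \emph{both}
real half-axes, because $(\xi',\eta')$ is tangent to $\cM'$. Hence the
given solution is single-valued on a punctured disc. In the upper
half-disc, its entries become bounded after multiplication by a power
of $\Delta\cdot\Jac f\cdot(e\circ f)$. The conjugate statement holds in
the lower half-disc. Now apply Lemma \ref{ode}.
\end{proof}

We next replace $\kappa$ by $\hat\kappa$ in \eqref{twist}. The argument
that gave \eqref{pfaff} yields a nonzero multiple $\delta\in\C[[x]]$ of
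$\Delta$ such that the module of this formal system is free over
$\C[[x]][1/\delta]$, with a basis of monomials $D_1,\dots,D_{n_1}$ in
the $\partial_i$. If $n_1>0$, we may take $D_1=1$. The formal system is
then equivalent to an integrable system
\begin{equation}\label{formal}
\partial_iU=\hat B_iU,\qquad U=(D_1b,\dots,D_{n_1}b).
\end{equation}
Fix a good arc $\gamma_0(t)=(v_0t,t)$ on which $\delta\neq0$.

\begin{Lem}\label{ramified}
The restriction of \eqref{formal} to $\gamma_0$ has an exponent $q$
such that $\re q(s)$, $s>0$, is not a polynomial in $1/s$.
\end{Lem}

\begin{proof}
Let $U$ be formed with the actual function $b$. Consider the operator
identities which express the $E^\alpha$ of weight $<k$, and the
$\partial_iD_j$, in terms of the $D_j$ modulo the formal equations.
Clear their denominators and replace their coefficients by smooth
functions with the same Taylor series. They then hold modulo
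\eqref{twist}, up to operators with flat coefficients. By
\eqref{closed}, on $\gamma_0$ we get
$|W|\leq s^{-C}|U|+O(s^\infty)|W|$ for small $s>0$. Hence $n_1>0$,
$|W|\leq2s^{-C}|U|$, and
\[
U'=A(s)U+O(s^\infty)|U|,
\]
where the expansion of $A$ is the matrix of the restricted formal
system. Take a formal fundamental matrix $\hat Hs^Ce^{\mathcal Q}$, and
use Borel's theorem to realize $\hat H$ by a matrix function $H$ for
$s>0$. The matrix $Hs^C$ and its inverse grow at most polynomially in
$1/s$, and $y=(Hs^C)^{-1}U$ satisfies
\[
y'=\mathcal Q'y+O(s^\infty)|y|.
\]

Suppose that the real parts of all exponents are polynomials in $1/s$.
Write $y=(y_+,y_-)$, where $y_+$ corresponds to the exponents whose
real parts tend to $+\infty$. For small $s>0$,
\[
-\frac{d}{ds}|y_+|^2\geq\frac{c}{s^2}|y_+|^2-|y|^2,\qquad
-\frac{d}{ds}|y_-|^2\leq|y|^2 .
\]
If $|y_+|\leq|y_-|$ for all small $s$, then $y$ is bounded. In that
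case $b$ grows at most polynomially, contrary to Lemma \ref{basic}(c).
Otherwise $|y_+|>|y_-|$ at some arbitrarily small $s$. This inequality
persists as $s$ decreases, and it follows that $|U|\geq e^{c'/s}$. Since
$|U|$ is bounded by a power of $1/|\det a|$, Lemma \ref{basic}(a) gives
$|\Jac f(\gamma_0(s))|\leq e^{-c''/s}$. This contradicts the
integrability of $\log|\Jac f\circ\gamma_0|$.
\end{proof}

We now eliminate $\kappa$ by dividing two formal solutions. Put
$s=\theta^\nu$ and $x'=v_0s+s^Ju$, with $J$ large. This embeds
$\C[[x]]$ in the field $\bF$ of fractions of $\C[[\theta,u]]$. The
derivations $\partial_i$ extend to $\bF$. They commute with the
automorphisms of $\bF$ that multiply $\theta$ by a $\nu$th root of
unity.

\begin{Pro}\label{form}
There are such an automorphism $\sigma$ and a closed form
$\omega=\sum\omega_i\,dx_i$ over $\bF$ with the following properties.
\begin{enumerate}
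\item[(a)] $\omega+\sigma\omega+\dots+\sigma^{\nu-1}\omega=0$.
\item[(b)] $\omega=dq_0+d\beta_0/\beta_0$, where $\beta_0\in\bF$,
$q_0\in\C[1/\theta]$, and $\re q_0\to-\infty$ as $\theta\to0^+$.
\item[(c)] The equations \eqref{wronsk} hold with $dr/r=\omega$.
\item[(d)] The field $\bE\subset\bF$ generated over $K$ by all
$\partial^\alpha\omega_i$ is finitely generated.
\end{enumerate}
\end{Pro}

\begin{proof}
Let $q$ be as in Lemma \ref{ramified}. The average of the conjugates of
$q$ is a polynomial in $1/s$. So we can choose $\sigma$ with
$\re(\sigma q-q)\not\equiv0$ for $\theta>0$.

For large $J$, $\delta$ is a power of $s$ times a unit of $\C[[s,u]]$,
and the equations of \eqref{formal} in the directions $u$ have
coefficients in $\C[[s,u]]$. By integrability, a formal solution on
$\{u=0\}$ with exponent $q$ extends to a solution of \eqref{formal}.
Its first component is $b_1=e^qs^c\beta$, with $c\in\C$ and
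$0\neq\beta\in\bF$. The coefficients of the system are fixed by
$\sigma$, so $b_2=e^{\sigma q}s^c\sigma\beta$ is also a solution. Put
$r=b_2/b_1$, computed in a differential field extension of $\bF$, and
\[
\omega=\frac{dr}{r}=(\sigma-1)\Big(dq+\frac{d\beta}{\beta}\Big).
\]
Then (a) holds, and so does (b) after replacing $r$ by $1/r$ if
necessary. By the formal equations \eqref{twist}, we have
$\hat\kappa b_i=\mu\xi_i$ and $\bar{\hat\kappa}b_i=\bar\mu\eta_i$, where
$\bar L_j\xi_i=0$ and $L_j\eta_i=0$. So $r$ has the form
\eqref{bifrac}, which gives (c).

All $\bar L_j^{\,i}r$ lie in $K(\xi_1,\xi_2)$, and an intermediate field
of a finitely generated extension is finitely generated. Hence, for
large $l'$, $\bar L_j^{\,l'}r$ is a rational function over $K$ of the
$\bar L_j^{\,i}r$ with $i<l'$. The same holds for $L_j$. Let $K_i$ be
the field generated over $K$ by the $E^\alpha r$ of weight $\leq i$. An
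operator of weight $i'$ sends $K_i$ into $K_{i+i'}$. Lemma
\ref{prolong}, applied with $l'$, gives $K_i=K_{i-1}$ for all large
$i$. Since $\bE\subset\bigcup K_i$, this proves (d).
\end{proof}

For an infinitesimal automorphism $X$, with corresponding solution $V$
of \eqref{pfaff}, we have
\begin{equation}\label{lambda}
\partial^\alpha\langle\omega,X\rangle=\Lambda_\alpha[\omega]\,V.
\end{equation}
Here the row $\Lambda_\alpha[\omega]$ is linear over $\cO[1/\Delta]$ in
the derivatives of $\omega$ of order $\leq|\alpha|$. It is defined for
any $1$-form, and
$\Lambda_{\alpha+e_i}=\partial_i\Lambda_\alpha+\Lambda_\alpha B_i$.

Let $\gamma_v$, $v\in\R^{m-1}$, be the arc $u=sv$. As $v$ varies in an
open set, these arcs fill an open subset of $M$. So, for $v$ outside a
nowhere dense set, $\gamma_v$ is good and any given finite set of
nonzero elements of $\bF$ has well defined nonzero restrictions to
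$\gamma_v$ in $\Bbbk=\C((\theta))$. We call such $v$ generic.
Restriction commutes with $\sigma$.

\begin{Lem}\label{relation}
There are an integer $k_1$ and elements $c_\alpha\in\bE$ such that
\begin{equation}\label{rel}
\Lambda_0[\omega]=\sum_{1\leq|\alpha|\leq k_1}
c_\alpha\,\Lambda_\alpha[\omega].
\end{equation}
\end{Lem}

\begin{proof}
Otherwise there is a column $V^*$ over $\bE$ with $\Lambda_0V^*=1$ and
$\Lambda_\alpha V^*=0$ for all $\alpha\neq0$. The denominators of all
the $\Lambda_\alpha$ are powers of one element, so we may restrict
these equations to a generic arc $\gamma_v$.

Let $\nabla$ be the connection defined by \eqref{pfaff} along
$\gamma_v$, acting on columns over $\Bbbk$. For every column $V$,
\[
\frac{d}{ds}(\Lambda_\alpha V)=\Lambda_\alpha\nabla V
+\sum_i\frac{d\gamma_{v,i}}{ds}\,\Lambda_{\alpha+e_i}V.
\]
Hence $\Sigma=\bigcap_{\alpha\neq0}\ker\Lambda_\alpha$ is stable under
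$\nabla$, and $\Lambda_0\colon(\Sigma,\nabla)\to(\Bbbk,d/ds)$ is a
morphism of differential modules. It is surjective because of $V^*$. By
Proposition \ref{mono}, the module of all columns is a direct sum of
modules of rank one. Its submodule $\Sigma$ is therefore semisimple,
and the morphism splits. We obtain a column $V$ over $\Bbbk$ with
$\nabla V=0$ and $\Lambda_0[\omega]V=1$.

Such a $V$ is a constant combination of those $V_j$ in Proposition
\ref{mono} for which $\lambda_j=0$. It is thus fixed by $\sigma$, so
$\Lambda_0[\sigma^j\omega]V=1$ for all $j$. Summing over $j$ and using
Proposition \ref{form}(a) gives $0=\nu$, which is absurd.
\end{proof}

We now pass from the formal object $\omega$ to a function on the
target.

\begin{Lem}\label{realize}
There are a good arc $\gamma$ and a meromorphic function $R$ on $O$
with the following properties. The function $\tilde r=R(f,\bar f)$ is
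holomorphic and nonzero on $\cM$ near $\gamma(s)$ for all small $s>0$,
and $\tilde r(\gamma(s))=O(s^\infty)$. The form
$\tilde\omega=d\tilde r/\tilde r$ satisfies \eqref{rel} at $\gamma(s)$
with some coefficients $\tilde c_\alpha(s)$. These coefficients, and
each derivative of $\tilde\omega$ at $\gamma(s)$, grow at most
polynomially in $1/s$.
\end{Lem}

\begin{proof}
By Proposition \ref{form}(d), $\bE=K(y_0,y_1,\dots,y_j)$, where
$y_1,\dots,y_j$ are algebraically independent over $K$ and the minimal
polynomial $g$ of $y_0$ over $K(y_1,\dots,y_j)$ lies in $\cO[y]$.
Choose $g_1\in\cO[y]$, nonzero in $\bE$ and divisible by
$\Delta\,\partial g/\partial y_0$, such that $\cO[y,1/g_1]$ contains the
$\omega_i$, the $c_\alpha$ and the first derivatives of $y$. The
derivations $\partial_i$ then define commuting holomorphic vector
fields, lifting $\partial/\partial x_i$, on the manifold
\[
\mathcal Y=\{(x,y)\colon g(x,y)=0,\ g_1(x,y)\neq0\}.
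\]
Each leaf of the resulting foliation is locally a graph over $x$. It
determines a closed holomorphic form $\tilde\omega$ and functions
$\tilde c_\alpha$ which satisfy the same polynomial differential
identities as $\omega$ and the $c_\alpha$. These include \eqref{wronsk}
and \eqref{rel}.

Let $\gamma=\gamma_v$ be generic. The restriction $\hat y(\theta)$ of
$y$ to $\gamma$ is a formal integral curve over $\gamma$, along which
$g_1\neq0$. For $1\leq i\leq j$, substitute
$y_i=p_i(\theta)+\theta^{J'}u_i$, where $p_i$ is the truncation of
$\hat y_i$ at a large degree $J'$. Since $\hat y_0$ is a simple root of
$g$, Hensel's lemma expresses the corresponding root $y_0$ as a power
of $\theta$ times a holomorphic function of $(\theta,u_1,\dots,u_j)$.
The function $g_1$ becomes a power of $\theta$ times a unit. The
equations for integral curves over $\gamma$ thus take the form required
by the Ramis--Sibuya theorem. We obtain a true integral curve in
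$\mathcal Y$, for small $\theta>0$, with expansion $\hat y$.

The leaf through this curve defines $\tilde\omega$ and
$\tilde c_\alpha$ near the half-arc, with the stated growth. The
function $\tilde r=\exp\int\tilde\omega$ is bifractional. By
Proposition \ref{form}(b),
\[
\log|\tilde r(\gamma(s))|=\re q_0+O(|\log s|)\leq-cs^{-1/\nu}.
\]
By Proposition \ref{mono}, $(f,\bar f)$ is a local biholomorphism
$\cM\to\cM'$ along the half-arc. Transport one germ of $\tilde r$ to
$\cM'$ and extend it to $R$ on $O$ by Lemma \ref{continue}. Then
$\tilde r=R(f,\bar f)$ along the whole half-arc by analytic
continuation.
\end{proof}

To finish the proof, we show that \eqref{rel} prevents $\tilde r$ from
being flat. We use the structure $\R_{\rm an}$ of globally subanalytic
sets \cite{DM}. It has definable choice. Its definable functions of one
variable are $C^1$ and monotone near $0^+$, and the positive ones are
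bounded below there by a power of the variable.

Write $R=R_1/R_2$ near $0$, with $R_1,R_2$ relatively prime. Extend
$R_1,R_2$ holomorphically to a neighborhood of a small closed ball
$\mathbb B\subset\C^{2N}$. Fix large integers $k_2$ and $C$. For small
$s>0$, consider triples $(H,\tilde H,c)$, where $H(Z)$ and
$\tilde H(\zeta)$ are polynomial mappings of $\C^N$ of degree
$\leq k_2$, and $c=(c_\alpha)_{1\leq|\alpha|\leq k_1}$ is a list of
complex numbers. Let $\cZ_s$ be the set of triples for which the
following hold at the point $\gamma(s)$.
\begin{enumerate}
\item $H_Z$ and $\tilde H_\zeta$ are invertible,
$(H,\tilde H)\in\mathbb B$, and $(R_1R_2)(H,\tilde H)\neq0$.
\item The $k_2$-jet of $\rho'(H,\tilde H)|_\cM$ vanishes.
\item With $\psi=\log R(H,\tilde H)|_\cM$, we have
$\Lambda_0[d\psi]=\sum c_\alpha\Lambda_\alpha[d\psi]$, and
$|c_\alpha|+|\partial^\alpha\psi|\leq s^{-C}$ for
$1\leq|\alpha|\leq k_1$.
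\end{enumerate}
The family $\cZ_s$ is definable, and so is the function
\[
\chi(s)=\inf_{\cZ_s}\big|R(H,\tilde H)(\gamma(s))\big|.
\]
The Taylor polynomials of $f$ and $\bar f$ at $\gamma(s)$, together
with the $\tilde c_\alpha(s)$, give a point of $\cZ_s$. By Lemma
\ref{realize}, $\chi(s)=O(s^\infty)$. Being definable, $\chi$ must
vanish for all small $s$.

Fix such an $s$. There is a definable $C^1$ curve in $\cZ_s$, with
parameter $\epsilon>0$, along which $\re\psi(\gamma(s))\to-\infty$ as
$\epsilon\to0$. Denote $d/d\epsilon$ by a dot, and put
\[
\xi(Z)=H_Z^{-1}\dot H,\qquad
\eta(\zeta)=\tilde H_\zeta^{-1}\dot{\tilde H},\qquad
X=\xi\cdot\partial_Z+\eta\cdot\partial_\zeta .
\]
For any holomorphic function $\Phi$, the $\epsilon$-derivative of
$\Phi(H,\tilde H)$ is $X(\Phi(H,\tilde H))$. By (1) and (2),
$\rho'(H,\tilde H)$ is an invertible matrix times $\rho$, up to terms
of order $k_2+1$ at $\gamma(s)$. Differentiating (2) therefore shows
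that $X\rho|_\cM$ vanishes to order $k_2$ at $\gamma(s)$.

It follows that $h=\rho_Z\xi$ satisfies \eqref{aut}, and that
$\eta=-\bar S_0h$, to an order which tends to infinity with $k_2$. The
formulas \eqref{lambda} with $|\alpha|\leq k_1$ use only finitely many
derivatives of these equations. So, if $k_2$ was chosen large enough,
\[
\partial^\alpha\dot\psi=\Lambda_\alpha[d\psi]\,V
\quad\text{at }\gamma(s),\qquad|\alpha|\leq k_1,
\]
where $V$ is formed from $h$. Condition (3) now gives
\[
\frac{d}{d\epsilon}\,\psi(\gamma(s))
=\sum_{1\leq|\alpha|\leq k_1}c_\alpha\,
\frac{d}{d\epsilon}\,\partial^\alpha\psi(\gamma(s)).
\]
The $c_\alpha$ are bounded along the curve. The functions
$\partial^\alpha\psi(\gamma(s))$ on the right are bounded and
definable, so they have bounded variation near $\epsilon=0$. Hence
$\re\psi(\gamma(s))$ is bounded as $\epsilon\to0$. This contradiction
proves Theorem \ref{tech}.\qed

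\section{Proofs of Theorems \ref{main1} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
By Theorem \ref{tech}, $\Jac f$ is not flat at $p$. Proposition
\ref{nonflat} gives the extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose first that $\Jac f\equiv0$. From the minors of $f_Z$ we obtain
a holomorphic vector field $v\not\equiv0$ on $\Omega$, smooth up to
$M$, with $f_Zv=0$. If $\rho_Zv$ vanished on $M$, applying the
$\bar L^\alpha$ would give $v=0$ on a dense subset of $M$, and hence in
$\Omega$. So $\re v$ or $\im v$ is transversal to $M$ at some point.
The function $\rho'(f,\bar f)$ vanishes on $M$ and is constant along
the integral curves of these two fields. It therefore vanishes on an
open subset of $\Omega$, and by analyticity $f(\Omega)\subset M'$.

Now let $\Jac f\not\equiv0$. If $M'$ is minimal at $f(p)$, Theorem
\ref{main2} applies. Otherwise we can choose coordinates in which
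$\rho'=\im w'-(\re w')\,\phi_1(z',\bar z',\re w')$. Then
$Ge^{-i\vartheta}$ is real on $M$, where
$\vartheta=\arctan\phi_1(F,\bar F,\re G)$ is smooth. Take an arc
$\gamma$ with $G\circ\gamma\not\equiv0$, and choose $g\in\cA$ with
$\im g=\vartheta\circ\gamma$ on the real axis. The function
$(G\circ\gamma)e^{-g}\in\cA$ is real on the real axis, so it is
analytic at $0$. Hence $\hat G\neq0$.

Setting $\zeta=0$, we see that the formal series
$\rho'(\hat f(Z),\bar{\hat f}(\zeta))$ is not zero. Write it as
$A\rho^j$, with $j\geq1$ and $A$ not divisible by $\rho$. If $\Jac f$
were flat, there would be $0\neq v\in\C[[Z]]^N$ with $\hat f_Zv=0$. The
field $v\cdot\partial_Z$ would annihilate $A\rho^j$, so $\rho$ would
divide $\rho_Zv$. Applying the $\bar L^\alpha$ would then give $v=0$.
Thus $\Jac f$ is not flat, and Proposition \ref{nonflat} completes the
proof.
\end{proof}

\end{document}
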